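# The quantitative isoperimetric inequality for fractional perimeters, with optimal dependence on the dimension and on the order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fraenkel asymmetry $A(E)$ and the fractional isoperimetric deficit $D_s(E)$ of a set $E\subset\mathbb R^N$ satisfy
$$A(E)^2\le C\,\frac Ns\,D_s(E)\qquad (N\ge1,\ 0<s\le1),$$
where $C$ is an explicit absolute constant. The exponent $2$ and the factor $N/s$ are optimal. For $N\ge2$ the same bound holds for the strong form of the inequality, which also controls the oscillation of the boundary. The case $s=1$ gives the optimal order in $N$ of the constant in the classical quantitative isoperimetric inequality.

## 1. Introduction

For a Borel set $E\subset\mathbb R^N$ and $0<s<1$, let
$$P_s(E)=\int_E\int_{E^c}\frac{dx\,dy}{|x-y|^{N+s}},$$
and let $P_1$ be the usual perimeter. Let $B$ be the unit ball. If $0<|E|<\infty$, define $r$ by $|B_r|=|E|$ and set
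$$D_s(E)=\frac{P_s(E)}{P_s(B_r)}-1,\qquad A(E,y)=\frac{|E\triangle B_r(y)|}{|E|},\qquad A(E)=\min_yA(E,y).$$
For $N\ge2$ we also use the oscillation
$$\mathcal O_s(E,y)=\frac{P_s(E)}{P_s(B_r)}-\frac{\int_E|x-y|^{-s}\,dx}{\int_{B_r}|x|^{-s}\,dx}\ \ge 0 .$$
For $s=1$ the divergence theorem gives $\mathcal O_1(E,y)=\frac1{2P_1(B_r)}\int_{\partial^*E}\big|\nu_E-\frac{x-y}{|x-y|}\big|^2d\mathcal H^{N-1}$.

### Previous results

The fractional isoperimetric inequality $D_s\ge0$ follows from Almgren and Lieb [1], and Frank and Seiringer [13] determined the equality cases. The following quantitative versions are known.

* Fusco, Millot and Morini [16] proved $A^{4/s}\le C(N,s)D_s$.
* Figalli, Fusco, Maggi, Millot and Morini [10] obtained the sharp exponent: $A^2\le C(N,s_0)D_s$ for $s\ge s_0$. Their constant is not explicit. In [10, Remark 1.2] they ask for an explicit constant and conjecture the rate $1/s_0$ as $s_0\to0$.
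* Frank and Lieb [12] derived the sharp exponent from a theorem of Christ [6], with a constant that is computable in principle. Tracking $s$ in their proof gives $C(N)/(s(1-s))$. Together with [10], this yields $A^2\le C(N)s^{-1}D_s$, with no bound on $C(N)$.
* Cinti, Merlino and Ruffini [7] proved the strong form $\min_y\{A(E,y)^2+\mathcal O_s(E,y)\}\le C(N,s)D_s(E)$. Their constant is not explicit, and stays bounded as $s\to1$.

For $s=1$, the sharp exponent is due to Fusco, Maggi and Pratelli [15]. Figalli, Maggi and Pratelli [11] gave an explicit constant, which grows like a large power of $N$. The strong form is due to Fusco and Julin [14]; see [17, 18] for recent work on computable constants.

Optimal dependence on the dimension is known for the Gaussian isoperimetric inequality [2] and for $L^2$ Sobolev inequalities [5, 9]. To our knowledge it was not known for the Euclidean isoperimetric inequality, for any $s\in(0,1]$.

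### New results

We use the weighted asymmetry
$$\mathcal W(E,y)=\frac1{|E|}\int_{E\triangle B_r(y)}\min\Big\{1,\ N\Big|\frac{|x-y|}r-1\Big|\Big\}\,dx,\qquad \mathcal W(E)=\min_y\mathcal W(E,y).$$
The minimum is attained (Section 5). We call any minimizer $y$ a *center* of $E$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $N\ge2$, $0<s\le1$ and $0<|E|<\infty$, and let $y$ be a center of $E$. Then*
$$A(E,y)^2+\mathcal W(E,y)+\mathcal O_s(E,y)\le C\,\frac Ns\,D_s(E). \tag{1.1}$$
*For $N=1$ the same holds without the term $\mathcal O_s$.*

**Corollary 2.** *For all $N\ge1$ and $0<s\le1$, the best constant $C^*(N,s)$ in the inequality $A^2\le C^*(N,s)D_s$ satisfies*
$$\frac Ns\le C^*(N,s)\le C\,\frac Ns .$$

For the lower bound, take two equal balls far apart. Then $A=1$ and $D_s\le2^{s/N}-1\le s/N$. Section 7 shows that, for $N\ge2$ and $s<1$, the order $N/s$ is also optimal arbitrarily close to the ball.

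The proof gives $C=\exp(e^{901})$. We have not tried to optimize this number; what matters is that it depends on neither $N$ nor $s$.

### Method

In the radial variable $w=|x|^{(N-s)/2}$, the oscillation $\mathcal O_s$ is an interaction energy with respect to the flat measure $dw\,d\sigma$. Its kernel depends on the radii only through their ratio. We use this in two ways.

* In a thin shell around the sphere, a chaining argument gives a dimension-free spectral gap for arbitrary measurable sets.
* Outside the shell, suitable changes of the variable $w$ decrease the energy. They allow us to apply the isoperimetric inequality to a set of small volume, which gains a logarithm.

Holes deep inside the ball are treated separately. Polarization then reduces the general case to sets near the ball.

Several ideas come from elsewhere. Splitting a perturbation into ranges, and using the sharp inequality itself on the large part, follows Dolbeault, Esteban, Figalli, Frank and Loss [9]. The reduction to a local statement along a continuous symmetrization is used in [6, 9]. Expansion in spherical harmonics is Fuglede's method, used for $P_s$ in [10]. Lemma 3 is a form of the $L^1$ fractional Hardy inequality [13], and can be viewed as a nonlocal calibration [4].

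Besides textbook facts, the proof of Theorem 1 uses only the inequality $D_s\ge0$, the properties of polarization stated in Section 6, and the limit of $(1-s)P_s$ as $s\to1$.

## 2. A formula for the deficit

In Sections 2–5 we assume $N\ge2$ and $0<s<1$. Let $S$ be the unit sphere, $|S|$ its area, and $\sigma$ the uniform probability measure on $S$. Put
$$L(F,G)=\iint_{x\in F,\ y\in G,\ |x|<|y|}\frac{dx\,dy}{|x-y|^{N+s}},\qquad Z=\int_S(2|\omega_1|)^{-s}d\sigma(\omega),\qquad H=\frac{|S|Z}{s}.$$

**Lemma 3.** *If $|F|<\infty$, then $L(F,F^c)=L(F^c,F)+H\int_F|x|^{-s}dx$.*

*Proof.* Let $L_\varepsilon$ be defined like $L$, with the integrable kernel $K_\varepsilon(z)=|z|^{-N-s}\chi_{\{|z|>\varepsilon\}}$. By Fubini's theorem, $L_\varepsilon(F,F^c)=L_\varepsilon(F^c,F)+\int_Fh_\varepsilon$, where
$$h_\varepsilon(x)=\int\operatorname{sign}(|y|-|x|)K_\varepsilon(x-y)\,dy=|S|\int_S\int_\varepsilon^\infty\operatorname{sign}(t+2x\cdot\omega)\,\frac{dt}{t^{1+s}}\,d\sigma(\omega).$$
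Averaging over $\omega$ and $-\omega$ replaces the sign by $\chi_{\{t>2|x\cdot\omega|\}}$. Hence $0\le h_\varepsilon(x)\uparrow H|x|^{-s}$ as $\varepsilon\downarrow0$, and monotone convergence finishes the proof. ∎

Since $P_s(F)=L(F,F^c)+L(F^c,F)$, we obtain
$$P_s(F)=H\int_F|x|^{-s}dx+2L(F^c,F),\qquad P_s(B)=\frac{H|S|}{N-s}. \tag{2.1}$$

Set
$$a=\frac{N-s}2,\qquad \kappa=\frac sa,\qquad q=2+\kappa=\frac Na .$$
Then $a\ge N/4$, $\ 2s/N\le\kappa\le4s/N$, and $\kappa<2$. We identify $x=w^{1/a}\theta$ with $(w,\theta)\in(0,\infty)\times S$, and write $dm=dw\,d\sigma$ and $V(F)=|F|/|B|$. Then
$$|x|^s=w^\kappa,\qquad \frac{dx}{|B|}=q\,w^{1+\kappa}dm,\qquad \frac{H\,dx}{P_s(B)}=2w^{1+\kappa}dm. \tag{2.2}$$

For an interval $J\subset(0,\infty)$, define
$$b(F;J)=\frac2{\kappa P_s(B)}\,L\big(F^c\cap\{w\in J\},\,F\cap\{w\in J\}\big),\qquad b(F)=b(F;(0,\infty)).$$
Clearly $b(F)\ge\sum_ib(F;J_i)$ whenever the intervals $J_i$ are disjoint.

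For $x=(w,\theta)$ and $y=(w',\theta')$ we have
$$|x-y|^2=|x||y|\big(\xi^2+|\theta-\theta'|^2\big),\qquad \xi=2\sinh\Big(\frac1{2a}\log\frac{w'}w\Big).$$
Also $|x|^{-(N+s)/2}dx=a^{-1}|S|\,dm$. Therefore
$$b(F;J)=\frac4Z\iint_{w<w',\ w,w'\in J}\frac{\chi_{F^c}(w,\theta)\,\chi_F(w',\theta')}{(\xi^2+|\theta-\theta'|^2)^{(N+s)/2}}\,dm\,dm'. \tag{2.3}$$

Finally, let
$$\phi(w)=\frac{2w(w^\kappa-1)}\kappa .$$
This function has the sign of $w-1$, and it is $m$-integrable on every set of finite volume. By (2.1) and (2.2),
$$\frac{P_s(F)}{P_s(B)}=\int_F2w\,dm+\kappa\,b(F)=\frac2qV(F)+\kappa\Big(b(F)-\int_F\phi\,dm\Big). \tag{2.4}$$
Since $b(B)=0$, for $|E|=|B|$ we get
$$\mathcal O_s(E,0)=\kappa\,b(E),\qquad \frac{D_s(E)}\kappa=b(E)-\int_{E\triangle B}|\phi|\,dm. \tag{2.5}$$

We record some elementary properties of $\phi$. We have $\phi(1)=0$, $\phi'(1)=2$ and $\phi''=2(1+\kappa)w^{\kappa-1}>0$. Moreover,
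$$2w^{1+\kappa}\log\frac1w\le|\phi(w)|\le2w\log\frac1w\qquad(0<w\le1). \tag{2.6}$$
For $w\ge1$ we have $\phi'(w)\le2w^\kappa(1+\log w)\le2w^{1+\kappa}$. By convexity,
$$\phi(w-c)\ge\phi(w)-4w^{1+\kappa}\qquad(1\le c\le2,\ w>c). \tag{2.7}$$

We fix the constants
$$\alpha_0=10^{-3},\qquad \eta=10^{-5},\qquad w_0=e^{-100},\qquad \Lambda=e^{900},$$
and put $I=(1-\eta,1+\eta)$.

## 3. A spectral gap in a thin shell

Let $\|\cdot\|$ be the norm of $L^2(\sigma)$. Let $\Pi$ be the orthogonal projection onto spherical harmonics of degree at most one.

**Proposition 4.** *Let $E$ be any Borel set, and put*
$$f=\chi_E-\chi_B,\qquad u(\theta)=\int_If(w,\theta)\,dw,\qquad M=\int_{\{w\in I\}}|f|\,|w-1|\,dm .$$
*Then $b(E;I)\ge2.4\,M-1.2\,\|\Pi u\|^2$.*

We first prove a multiplier estimate. For $\alpha\in(0,\pi)$, write $\delta=2\sin(\alpha/2)$. The angle between two independent uniform points of $S$ has law $c_N\sin^{N-2}\alpha\,d\alpha$. Define
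$$d\mu=\frac{c_N}Z\,\delta^{2-N-s}\sin^{N-2}\alpha\,d\alpha=\frac{c_N}Z\,\delta^{-s}\cos^{N-2}\frac\alpha2\,d\alpha .$$
Substituting $|\omega_1|=\sin(\alpha/2)$ in the definition of $Z$ shows that $\mu$ is a probability measure. Its density is decreasing, so Chebyshev's integral inequality gives
$$\int\varphi\,d\mu\ge\frac1\pi\int_0^\pi\varphi\,d\alpha\qquad\text{for every nonincreasing }\varphi\ge0. \tag{3.1}$$
Under $\mu$, the variable $\cos^2(\alpha/2)$ has the Beta$(\frac{N-1}2,\frac{1-s}2)$ distribution. Hence
$$\int\cos^2\frac\alpha2\,d\mu=\frac{N-1}{N-s}. \tag{3.2}$$

For $i\ge0$, let $J_i=[2^{-i}\alpha_0,2^{1-i}\alpha_0)$. Define $n=n(\alpha)$ to be $2^i$ on $J_i$, and $1$ for $\alpha\ge2\alpha_0$. Put $\hat\alpha=n\alpha$. Then
$$\alpha_0\le\hat\alpha\le\alpha+2\alpha_0,\qquad n\delta\le\hat\alpha,$$
and $\alpha\mapsto\hat\alpha$ maps each $J_i$ linearly onto $J_0$.

Let $p_k(\alpha)$ be the zonal spherical harmonic of degree $k$, as a function of the angle, normalized by $p_k(0)=1$.

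**Lemma 5.** *We have $\int(n\delta)^{-2}d\mu\ge1$, and*
$$\lambda_k:=\int\frac{1-p_k(\hat\alpha)}{n^2\delta^2}\,d\mu\ge0.62\qquad\text{for all }k\ge2 .$$

*Proof.* By (3.1), $\mu((0,2\alpha_0))\ge2\alpha_0/\pi$. On this interval $n\delta\le2\alpha_0$, which gives the first claim.

For integers $j\ge0$, let
$$g(j)=\int\frac{1-\cos j\hat\alpha}{n^2\delta^2}\,d\mu .$$
We show that
$$g(1)\ge0.499,\qquad g(2)\ge1.998\,\frac{N-1}{N-s}\ge0.999,\qquad g(j)\ge1\quad(j\ge3). \tag{3.3}$$
We use $(1-\cos t)/t^2\ge\psi(t):=(\frac12-\frac{t^2}{24})_+$.

*Case $j=1,2$.* If $n>1$, then $\hat\alpha<2\alpha_0$, so
$$\frac{1-\cos j\hat\alpha}{n^2\delta^2}\ge0.999\,\frac{j^2}2\ge0.999\,\frac{1-\cos j\alpha}{\delta^2}.$$
The inequality between the outer terms is trivial if $n=1$. The last fraction equals $1/2$ for $j=1$ and $2\cos^2(\alpha/2)$ for $j=2$. Now use (3.2).

*Case $3\le j\le1000$.* The integrand is at least $j^2\psi(j(\alpha+2\alpha_0))$, which is nonincreasing in $\alpha$. The function $\psi$ is at most $1/2$, vanishes beyond $\sqrt{12}$, and has integral $2/\sqrt3$ over $(0,\infty)$. By (3.1),
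$$g(j)\ge\frac j\pi\Big(\frac2{\sqrt3}-j\alpha_0\Big).$$
The right side is concave in $j$, and exceeds $1$ at $j=3$ and at $j=1000$.

*Case $j>1000$.* The Lebesgue average of $1-\cos j\hat\alpha$ over $J_i$ is at least
$$1-\frac{|\sin(j\alpha_0/2)|}{j\alpha_0/2}\ge1-2\sin\tfrac12>0.04 .$$
For $i\ge1$, the density of $\mu$ on $J_i$ is at least $\mu(J_{i-1})/(2|J_i|)$. Thus
$$g(j)\ge\frac{0.04}{4\alpha_0^2}\sum_{i\ge1}\frac{\mu(J_{i-1})}2\ge\frac{0.01}{\pi\alpha_0}>1 .$$
This proves (3.3).

If $N=2$, then $p_k(\alpha)=\cos k\alpha$ and the lemma follows. Let $N\ge3$ and $\nu=(N-2)/2$. The cosine expansion of the Gegenbauer polynomials [19, §4.9] reads
$$p_k(\alpha)=\sum_{i=0}^k\binom ki\frac{(\nu)_i(\nu)_{k-i}}{(2\nu)_k}\cos\big((k-2i)\alpha\big),$$
where $(\nu)_i$ is the rising factorial. Equivalently, $p_k(\alpha)=\mathbb E\cos(Y_k\alpha)$, where $Y_k$ is constructed as follows. Choose $\tau$ with law Beta$(\nu,\nu)$, and let $Y_k$ be a sum of $k$ conditionally independent signs, each positive with probability $\tau$. Hence $\lambda_k=\mathbb E\,g(|Y_k|)$. Using $\tau(1-\tau)\le1/4$ and (3.3), we conclude as follows.

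* If $k=2$, then $\mathbb P(|Y_2|=2)=\frac N{2(N-1)}$, so $\lambda_2\ge0.999$.
* If $k=2l\ge4$, then $\mathbb P(Y_k=0)\le\binom{2l}l4^{-l}\le\frac38$, so $\lambda_k\ge\frac58\cdot0.999>0.62$.
* If $k=2l+1\ge3$, then $\mathbb P(|Y_k|=1)\le\binom{2l+1}l4^{-l}\le\frac34$, so $\lambda_k\ge\frac34\cdot0.499+\frac14\cdot0.999>0.62$. ∎

*Proof of Proposition 4.* Let $(e,e')$ be a uniformly random orthonormal pair in $\mathbb R^N$, and put $\theta_t=e\cos t+e'\sin t$. The law of $(\theta_t,\theta_{t+\alpha})$ does not depend on $t$, and it is invariant under exchanging the two points.

In $\mathbb R\times S$, let $\tilde E=\{w\le1-\eta\}\cup(E\cap\{w\in I\})$. For $h>0$ define
$$T(\alpha,h)=\mathbb E\,\big|\{w\in\mathbb R:\ (w,\theta_0)\notin\tilde E,\ (w+h,\theta_\alpha)\in\tilde E\}\big|,\qquad Q(\alpha)=\int_0^\infty T(\alpha,h)\,dh .$$
Only those $w$ with $w,w+h\in I$ contribute. In particular, $T(\alpha,h)=0$ for $h\ge2\eta$.

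*Step 1: the kernel.* If $w$ and $w'=w+h$ lie in $I$, then $\xi\le1.001\,h/a\le4.01\,h/N$. Hence $\frac{N+s}2\xi^2\le7h^2$. If also $h\le\alpha/50$, then $h/\delta\le\pi/100$, and so
$$(1+\xi^2/\delta^2)^{-(N+s)/2}\ge1-7h^2/\delta^2\ge0.99 .$$
By (2.3) and the definition of $\mu$,
$$b(E;I)\ge3.96\int\frac1{\delta^2}\int_0^{\alpha/50}T(\alpha,h)\,dh\,d\mu(\alpha).$$

*Step 2: chaining.* Consider the points $(w+ih,\theta_{i\alpha})$ for $0\le i\le n$. If the first is outside $\tilde E$ and the last is inside, then some step passes from outside to inside. Hence $T(n\alpha,nh)\le n\,T(\alpha,h)$. Since $n\alpha/50\ge\alpha_0/50=2\eta$, it follows that
$$\int_0^{\alpha/50}T(\alpha,h)\,dh\ge\frac{Q(\hat\alpha)}{n^2}.$$
Thus
$$b(E;I)\ge3.96\int\frac{Q(\hat\alpha)}{n^2\delta^2}\,d\mu. \tag{3.4}$$

*Step 3: computing $Q$.* By definition,
$$Q(\alpha)=\mathbb E\iint_{w<w',\ w,w'\in I}\big(\chi_{\{w>1\}}-f(w,\theta_0)\big)\big(\chi_{\{w'<1\}}+f(w',\theta_\alpha)\big)\,dw\,dw'.$$
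The product of the two indicators vanishes. The two terms linear in $f$ add up to $\int_{\{w\in I\}}(w-1)f\,dm=M$. By exchangeability, the quadratic term equals $-\frac12\mathbb E[u(\theta_0)u(\theta_\alpha)]$.

Write $u=\sum_ku_k$ in spherical harmonics. The Funk–Hecke formula gives
$$Q(\alpha)=\Big(M-\frac12\|u\|^2\Big)+\frac12\sum_{k\ge1}\big(1-p_k(\alpha)\big)\|u_k\|^2 .$$
The first bracket equals $Q(0)\ge0$, and every term of the sum is nonnegative. By (3.4) and Lemma 5,
$$b(E;I)\ge3.96\cdot0.62\,\Big(M-\frac12\|u\|^2+\frac12\sum_{k\ge2}\|u_k\|^2\Big)\ge2.4\Big(M-\frac12\|\Pi u\|^2\Big).\qquad∎$$

## 4. Estimates away from the shell

Put $\phi_\Lambda(t)=\phi(t)+\Lambda t^{1+\kappa}$. This is positive for $t\ge1$. For $t\le1$, (2.6) gives $\phi_\Lambda(t)\ge-2\sqrt t+\Lambda t^3$, and the right side is negative only if $t^{5/2}<2/\Lambda$. Therefore
$$\phi_\Lambda\ge-3\Lambda^{-1/5}\quad\text{on }(0,\infty). \tag{4.1}$$

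**Lemma 6 (small sets).** *Let $J\subset(0,\infty)$ be an open interval. Let $\Phi:J\to(0,\ell)$, with $\ell\le\infty$, be a $C^1$ diffeomorphism satisfying*
$$\Phi(w)/w\le|\Phi'(w)|\le1 .$$
*Put $G=E\cap\{w\in J\}$ if $\Phi$ is increasing, and $G=E^c\cap\{w\in J\}$ if $\Phi$ is decreasing. If $V(G)\le e^{-\Lambda}$, then*
$$b(E;J)\ge\int_G\phi_\Lambda(\Phi(w))\,|\Phi'(w)|\,dm .$$

*Proof.* Let $F=\{(\Phi(w),\theta):(w,\theta)\in G\}$. Since $F\subset\{w<\ell\}$, we have $b(F)=b(F;(0,\ell))$.

The integral (2.3) for $b(F;(0,\ell))$ runs over pairs whose inner point is outside $F$ and whose outer point is in $F$. Their preimages under $\Phi$ are pairs whose inner point is outside $E$ and whose outer point is in $E$. In the decreasing case this holds because both the order and the membership are reversed.

The bound $|(\log\Phi)'|\ge1/w$ shows that $\Phi$ does not decrease $|\log(w'/w)|$, so it does not increase the kernel in (2.3). Both Jacobians are at most $1$. Hence $b(F)\le b(E;J)$.

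Since $\Phi(w)\le w$ and $|\Phi'|\le1$, we have $V:=V(F)\le V(G)\le e^{-\Lambda}$. We may assume $V>0$. The fractional isoperimetric inequality gives
$$\frac{P_s(F)}{P_s(B)}\ge V^{2/q}=V\cdot V^{-\kappa/q}\ge V\Big(1+\frac{\kappa\Lambda}q\Big).$$
By (2.4), (2.2) and $2/q\le1$,
$$b(F)\ge\int_F\phi\,dm+\frac{\Lambda V}q=\int_F\phi_\Lambda\,dm .$$
Changing variables proves the lemma. ∎

**Lemma 7 (holes).** *For every Borel set $E$,*
$$b(E;(0,1-\eta))\ge\int_{E^c\cap\{w<1-\eta\}}\big(2|\phi|-50\,w^{1+\kappa}\big)\,dm .$$

*Proof.* We first bound $H$ from below. For $p>-1$,
$$\int|\omega_1|^{p+2}d\sigma=\frac{p+1}{N+p}\int|\omega_1|^pd\sigma .$$
Use this with $p=-s$, and then apply Jensen's inequality to the probability measure $N\omega_1^2\,d\sigma$:
$$\int|\omega_1|^{-s}d\sigma=\frac{N-s}{N(1-s)}\int|\omega_1|^{-s}N\omega_1^2\,d\sigma\ge\frac{N-s}{N(1-s)}\Big(\frac3{N+2}\Big)^{-s/2}.$$
Since $(N-s)/N\ge1-s/2\ge2^{-s}$, we obtain
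$$H\ge\frac{|S|}{s(1-s)}\Big(\frac N{48}\Big)^{s/2}. \tag{4.2}$$

For $0<\rho<1$ and $|x|<\rho$, let $U_\rho(x)=\int_{|y|>\rho}|x-y|^{-N-s}dy$. Lemma 3, applied to $B_\rho\setminus E$, gives
$$H\int_{B_\rho\setminus E}|x|^{-s}dx\le L(B\setminus E,B\cap E)+\int_{B_\rho\setminus E}U_\rho\,dx. \tag{4.3}$$

Put $z=\rho^2-|x|^2$. The ray from $x$ in direction $\omega$ leaves $B_\rho$ at distance $z/\big(\sqrt{z+(x\cdot\omega)^2}+x\cdot\omega\big)$. The function $x\cdot\omega$ has mean zero and mean square at most $1/N$. By Jensen's inequality,
$$U_\rho(x)=\frac{|S|}{s\,z^s}\int\Big(\sqrt{z+(x\cdot\omega)^2}+x\cdot\omega\Big)^sd\sigma\le\frac{|S|}{s\,z^s}\Big(z+\frac1N\Big)^{s/2}.$$
Put $d=1-|x|^2$ and $\zeta=\sqrt{48(Nd+1)}/(Nd)$. By (4.2),
$$\int_{|x|}^1U_\rho(x)\,2\rho\,d\rho\le\frac{|S|\,d^{1-s}}{s(1-s)}\Big(d+\frac1N\Big)^{s/2}\le H\,d\,\zeta^s .$$
Integrating (4.3) against $2\rho\,d\rho$ on $(0,1)$ therefore yields
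$$2L(B\setminus E,B\cap E)\ge H\int_{B\setminus E}2d\,\big(|x|^{-s}-\zeta^s\big)\,dx .$$

By concavity, $\zeta^s\le1+s(\zeta-1)$ and $2|x|^2(|x|^{-s}-1)\le sd$. Hence
$$2d\big(|x|^{-s}-\zeta^s\big)\ge2(|x|^{-s}-1)+\frac sN\Big(Nd-2\sqrt{48(Nd+1)}\Big)\ge2(|x|^{-s}-1)-\frac{49s}N,$$
where the last step uses $2\sqrt{48(Nd+1)}\le Nd+49$. By scaling, for every radius $\rho>0$,
$$2L(B_\rho\setminus E,B_\rho\cap E)\ge H\int_{B_\rho\setminus E}\Big[2|x|^{-s}-\Big(2+\frac{49s}N\Big)\rho^{-s}\Big]dx .$$

Choose $\rho^a=1-\eta$. Then
$$(2+49s/N)\rho^{-s}\le(2+24.5\kappa)(1+2\eta\kappa)\le2+25\kappa .$$
Divide by $\kappa P_s(B)$ and use (2.2). ∎

## 5. Stability in a neighborhood of fixed size

We begin with three facts about $\mathcal W$, valid for all $N\ge1$. Normalize $|E|=|B|$, and let $\Psi(x)=\max\{-1,\min\{1,N(1-|x|)\}\}$. Then
$$|B|\,\mathcal W(E,y)=\int_B\Psi\,dx-\int_E\Psi(x-y)\,dx. \tag{5.1}$$

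First, $\Psi+1$ is nonnegative, Lipschitz and compactly supported. So $y\mapsto\int_E(\Psi+1)(x-y)\,dx$ is nonnegative, of class $C^1$, and vanishes at infinity. It attains its maximum, so a center exists. If $0$ is a center, differentiation gives
$$\int_{E\cap\{||x|-1|<1/N\}}\frac x{|x|}\,dx=0. \tag{5.2}$$

Second, (5.1) gives
$$|\mathcal W(E)-\mathcal W(F)|\le\frac{|E\triangle F|}{|B|}\qquad\text{if }|E|=|F|=|B|. \tag{5.3}$$

Third, for $0<t\le1$ the shell $\{N||x|-1|<t\}$ has volume at most $(e^t-1+t)|B|\le et|B|$. Hence $A(E,y)\le et+\mathcal W(E,y)/t$. Since $\mathcal W(E,y)\le2$, optimizing in $t$ gives
$$A(E,y)^2\le4e\,\mathcal W(E,y)\le11\,\mathcal W(E,y). \tag{5.4}$$

Put $\varepsilon_0=e^{-2\Lambda}/11$.

**Proposition 8.** *Let $N\ge2$, $0<s<1$ and $|E|=|B|$. Suppose that $0$ is a center of $E$ and that $\mathcal W(E)\le\varepsilon_0$. Then*
$$\mathcal W(E)\le85\,\frac Ns\,D_s(E),\qquad \mathcal O_s(E,0)\le26\,\frac Ns\,D_s(E).$$

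*Proof.* We may assume $P_s(E)<\infty$. By (5.4), $V(E\triangle B)\le e^{-\Lambda}$.

Split $E\triangle B$ into $X_-$, $X_0$ and $X_+$, according to whether $w\le1-\eta$, $w\in I$, or $w\ge1+\eta$. Let $\Gamma_-,\Gamma_0,\Gamma_+$ be the integrals of $|\phi|\,dm$ over these three sets. Put
$$R=\int_{X_-\cup X_+}w^{1+\kappa}dm\le1,$$
and let $f,u,M$ be as in Proposition 4. Taylor's formula for $\phi$ at $1$ gives
$$\Gamma_0\le2.01\,M. \tag{5.5}$$

*Step 1: the low modes.* Let $J=((1-1/N)^a,(1+1/N)^a)$. It contains $I$, because $a\ge N/4$. Put
$$v(\theta)=\int_Jf(w,\theta)\,w^{1+\kappa}dw .$$
By (5.2), $v$ has no component of degree one. The volume constraint says that $\int fw^{1+\kappa}dm=0$, so $|\int v\,d\sigma|\le R$. Hence $\|\Pi v\|\le R$.

Next, $|u-v|\le e_1+e_2$, where
$$e_1=4\int_I|f|\,|w-1|\,dw\le4\eta^2,\qquad e_2=\int_{J\setminus I}|f|\,w^{1+\kappa}dw\le\frac{(1+1/N)^N}q\le\frac32 .$$
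We have $\int e_1\,d\sigma=4M$ and $\int e_2\,d\sigma\le R$. Therefore
$$\|\Pi u\|^2\le3\big(16\eta^2M+\tfrac32R+R^2\big)\le48\eta^2M+8R .$$
Proposition 4 now gives $b(E;I)\ge2.39\,M-10R$.

*Step 2: a first lower bound for $b(E)$.* Apply Lemma 6 on $(1+\eta,\infty)$ with $\Phi(w)=w-1-\eta$. By (2.7),
$$b(E;(1+\eta,\infty))\ge\Gamma_+-4\int_{X_+}w^{1+\kappa}dm .$$
Adding this to Step 1 and Lemma 7, we get
$$b(E)\ge2.39\,M+\Gamma_++2\Gamma_--60R. \tag{5.6}$$

*Step 3: a second lower bound for $b(E)$.* We apply Lemma 6 on two disjoint intervals. In both cases $G\subset E\triangle B$, so the volume hypothesis holds.

On $(1+\eta/2,\infty)$, take $\Phi(w)=w-1-\eta/2$. For $w\ge1+\eta$ we have $\Phi(w)\ge\eta w/4$. By (2.7),
$$\phi_\Lambda(\Phi(w))\ge\phi(w)+\big(\Lambda(\eta/4)^3-4\big)w^{1+\kappa}\ge\phi(w)+1000\,w^{1+\kappa}.$$

On $(w_0,1-\eta/2)$, take
$$\Phi(w)=w_0^2\Big(\frac1w-\frac1{1-\eta/2}\Big).$$
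This map is decreasing, and $\Phi/w\le w_0^2/w^2=|\Phi'|\le1$. For $w_0<w\le1-\eta$ we have $w_0^2\eta/2\le\Phi\le1$ and $|\Phi'|\ge w_0^2$. Since $\phi\ge-1$ by (2.6),
$$\phi_\Lambda(\Phi)\,|\Phi'|\ge\frac{\Lambda w_0^8\eta^3}8-1\ge1000\ge1000\,w^{1+\kappa}.$$

On the remaining parts of the two intervals we have $\eta/2<|w-1|<\eta$. There (4.1) gives
$$\phi_\Lambda(\Phi)\,|\Phi'|\ge-3\Lambda^{-1/5}\ge-0.01\,|w-1| .$$

Finally, (2.6) gives $|\phi|\ge200\,w^{1+\kappa}$ for $w\le w_0$. So the region $w\le w_0$ contributes at most $\Gamma_-/200$ to $R$. Altogether,
$$b(E)\ge\Gamma_++1000R-5\Gamma_--0.01\,M. \tag{5.7}$$

*Step 4: conclusion.* Take $0.9$ times (5.6) plus $0.1$ times (5.7):
$$b(E)\ge2.15\,M+\Gamma_++1.3\,\Gamma_-+46R .$$
By (2.5) and (5.5),
$$D_s(E)/\kappa\ge0.14\,M+0.3\,\Gamma_-+46R .$$
Since $\kappa\ge2s/N$, this implies
$$M+\Gamma_-+R\le5\,\frac Ns\,D_s(E). \tag{5.8}$$

On $I$ we have $N||x|-1|=N|w^{1/a}-1|\le1.001\,q\,|w-1|$. Since $q<4$, (2.2) gives $\mathcal W(E)\le17M+4R$. With (5.8), this proves the first claim.

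For the second, use (2.5), (5.5), $\kappa<2$ and $\kappa\phi\le2w^{1+\kappa}$:
$$\mathcal O_s(E,0)=D_s(E)+\kappa(\Gamma_0+\Gamma_-+\Gamma_+)\le D_s(E)+5M+2\Gamma_-+2R .$$
Now apply (5.8). ∎

## 6. Proof of Theorem 1

### The case $N\ge2$, $s<1$

Let $\Sigma$ be a half-space, and let $E'$ be the reflection of $E$ in $\partial\Sigma$. The polarization of $E$ is
$$E^\Sigma=\big((E\cup E')\cap\Sigma\big)\cup\big((E\cap E')\setminus\Sigma\big).$$
We use two standard facts; see [3, 20].

1. Polarization preserves volume. It does not increase $\int_E\int_{E^c}k(|x-y|)\,dx\,dy$ for any nonincreasing $k\ge0$. In particular, $P_s(E^\Sigma)\le P_s(E)$.
2. If $|E|=|B|$, there are half-spaces $\Sigma_1,\Sigma_2,\dots$ such that the sets $E_0=E$, $E_j=E_{j-1}^{\Sigma_j}$ satisfy $|E_j\triangle B|\to0$.

Normalize $|E|=|B|$ and $y=0$. If $\mathcal W(E)\le\varepsilon_0$, then Proposition 8 and (5.4) give (1.1) with the constant $12\cdot85+26=1046$.

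Suppose that $\mathcal W(E)>\varepsilon_0$. By fact 2 and (5.3), there is $j$ with
$$\mathcal W(E_j)\le\varepsilon_0<\mathcal W(E_{j-1}).$$
Write $\Sigma_j=\{x\cdot\omega\le t_0\}$. For $t\ge t_0$, let $F_t$ be the polarization of $E_{j-1}$ with respect to $\{x\cdot\omega\le t\}$.

The reflections of $E_{j-1}$ in these parallel hyperplanes are translates of one set of finite measure. Hence $t\mapsto\chi_{F_t}$ is continuous in $L^1$. Moreover, $F_{t_0}=E_j$, and
$$|F_t\triangle E_{j-1}|\le2\,|E_{j-1}\cap\{x\cdot\omega>t\}|\to0\qquad(t\to\infty).$$
By (5.3) and the intermediate value theorem, $\mathcal W(F_t)=\varepsilon_0$ for some $t$. Apply Proposition 8 to a translate of $F_t$, and use fact 1:
$$\varepsilon_0\le85\,\frac Ns\,D_s(F_t)\le85\,\frac Ns\,D_s(E).$$

We always have $A(E,y)^2\le4$, $\mathcal W(E,y)\le2$ and $\mathcal O_s(E,y)\le1+D_s(E)$. So the left side of (1.1) is at most
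$$7+D_s(E)\le\Big(\frac{595}{\varepsilon_0}+1\Big)\frac Ns\,D_s(E)\le\exp(e^{901})\,\frac Ns\,D_s(E).$$

### The case $N=1$, $s<1$

Normalize $|E|=1$. For $0<v<1$, let
$$x(v)=\inf\{x:\ |E\cap(-\infty,x)|\ge v\}.$$
This map pushes Lebesgue measure on $(0,1)$ to Lebesgue measure on $E$, and $Y(v)=x(v)-v$ is nondecreasing. Translate $E$ so that $Y(1/2)=0$. Let $\tilde Y$ be $Y$ truncated to $[-\frac12,\frac12]$, and put $\Delta=Y(v+h)-Y(v)$.

For an integrable kernel $k$, we have $\int_E\int_{E^c}k(x-y)=\|k\|_1-\int_E\int_Ek(x-y)$. Apply this to $E$ and to $(0,1)$, with $k(z)=\min\{|z|^{-1-s},j\}$, and let $j\to\infty$. Fatou's lemma gives
$$
\begin{aligned}
P_s(E)-P_s((0,1))&\ge2\int_0^1\!\int_0^{1-h}\big[h^{-1-s}-(h+\Delta)^{-1-s}\big]dv\,dh\\
&\ge\int_0^{1/2}h^{-1-s}\int_0^{1-h}\min\{1,\Delta\}\,dv\,dh .
\end{aligned}
$$
The second step uses $1-(1+t)^{-1-s}\ge\frac12\min\{1,t\}$.

Now $\min\{1,\Delta\}\ge\tilde Y(v+h)-\tilde Y(v)$. By monotonicity of $\tilde Y$, the inner integral is therefore at least
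$$\int_{1-h}^1\tilde Y-\int_0^h\tilde Y\ge2h\,\|\tilde Y\|_1 .$$
Thus $P_s(E)-P_s((0,1))\ge\|\tilde Y\|_1/(1-s)$. Since $P_s((0,1))=2/(s(1-s))$, we get $\|\tilde Y\|_1\le2D_s(E)/s$.

The function $t\mapsto\Psi(2t-1)$ is $2$-Lipschitz, with values in $[-1,1]$. By the rescaled form of (5.1),
$$\mathcal W(E)\le\int_0^1\big[\Psi(2v-1)-\Psi(2x(v)-1)\big]dv\le4\|\tilde Y\|_1\le\frac8s\,D_s(E).$$
Together with (5.4), this proves the claim.

### The case $s=1$

We may assume that $E$ has finite perimeter. Then $(1-s)P_s(E)\to K_NP_1(E)$ as $s\uparrow1$, where $K_N>0$ depends only on $N$ [8]. Boundedness of $E$ is not needed here. Indeed,
$$P_s(E)=\frac12\int|E\triangle(E+z)|\,|z|^{-N-s}dz,$$
and the quotient $t^{-1}|E\triangle(E+t\omega)|$ is at most $\min\{P_1(E),2|E|/t\}$ and tends to $\int_{\partial^*E}|\nu_E\cdot\omega|\,d\mathcal H^{N-1}$ as $t\downarrow0$.

Hence $D_s(E)\to D_1(E)$. For $N\ge2$, dominated convergence also gives $\mathcal O_s(E,y)\to\mathcal O_1(E,y)$. The center $y$ does not depend on $s$, so (1.1) passes to the limit. ∎

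## 7. Optimality near the ball

**Proposition 9.** *There is an absolute constant $c>0$ such that, for all $N\ge2$, $0<s<1$ and $0<t\le1$, some set $E\subset\mathbb R^N$ satisfies*
$$ct\le A(E)\le32t,\qquad D_s(E)\le\frac{4s}N\,t^2 .$$

*Proof.* Let $u(\theta)=\min\{1,\sqrt N|\theta_1|\}$ and $E=\{w<1+tu(\theta)\}$. Then
$$V:=V(E)=\int(1+tu)^qd\sigma=(1+t\lambda)^q$$
for some $\lambda\in[0,1]$. In particular, $1\le V\le16$.

Drop $\xi$ in (2.3), and use $|u(\theta)-u(\theta')|^2\le N(\theta_1-\theta_1')^2$ and symmetry in the coordinates:
$$b(E)\le\frac{t^2}Z\iint\frac{|u(\theta)-u(\theta')|^2}{|\theta-\theta'|^{N+s}}\,d\sigma\,d\sigma'\le\frac{t^2}Z\iint|\theta-\theta'|^{2-N-s}d\sigma\,d\sigma'=t^2 .$$
The last equality holds because $\mu$ is a probability measure. By (2.4) and Hölder's inequality, $P_s(E)/P_s(B)\le V^{2/q}+\kappa t^2$. Hence $D_s(E)\le\kappa t^2\le4st^2/N$.

Next,
$$A(E,0)=\frac1V\int\big|(1+tu)^q-(1+t\lambda)^q\big|\,d\sigma .$$
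The derivative of $w^q$ on $[1,2]$ lies between $2$ and $32$. Thus
$$32t\ge A(E,0)\ge\frac t8\int|u-\lambda|\,d\sigma\ge\frac t8\operatorname{Var}_\sigma(u).$$
The set $E$ is symmetric in all coordinate hyperplanes, and such sets satisfy $A(E,0)\le3A(E)$ (see [16, Section 2]).

Finally, $\operatorname{Var}_\sigma(u)>0$ for each $N\ge2$. As $N\to\infty$, it converges to the variance of $\min\{1,|\gamma|\}$ with $\gamma$ a standard Gaussian, which is positive. So it is bounded below by an absolute constant. ∎
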